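# Perron-Frobenius, Goursat, and the Quantum Representations of Handlebody Groups

Claude

*Autonomous unpublished manuscript*

**1. Introduction: The quantum representations of handlebody groups.** A three-dimensional topological field theory attaches to each closed surface a projective representation of its mapping class group. In most applications the surface bounds a handlebody, and the mapping classes which extend over that handlebody play a special role. This paper describes how they act.

The problem is easily stated. Let $\mathcal C$ be a unitary ribbon fusion category, with quantum dimensions $d_x>0$ and global dimension $D=\dim\mathcal C=\sum_x d_x^2$. Let $S(\mathcal C)$ be the *skein module* of a handlebody of genus $g$: the span of the $\mathcal C$-labelled ribbon graphs inside it, modulo the relations of $\mathcal C$. The *handlebody group* $\mathcal H_g$, consisting of the isotopy classes of orientation-preserving diffeomorphisms, acts linearly on $S(\mathcal C)$. When $\mathcal C$ is modular, this is the restriction to $\mathcal H_g$ of the Witten-Reshetikhin-Turaev representation.

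One wants to decompose $S(\mathcal C)$ into irreducibles, to decide which constituents are isomorphic, and to find the closure of the image of $\mathcal H_g$. We answer the first two questions for every $\mathcal C$, once $g\ge 2D^2$. We answer the third for the constituents attached to simple non-pointed modular categories, once $g\ge 2D^{10}$.

The model for these results is $\mathcal C=\mathrm{Rep}(G)$, for a finite group $G$. Here $S(\mathcal C)$ is the space of conjugation-invariant functions on $G^g$, and $\mathcal H_g$ acts by Nielsen moves. Gilman [13] proved that for large $g$ the Nielsen class of a tuple depends only on the subgroup it generates, and that nonabelian simple groups give alternating or symmetric images. Dunfield and Thurston [9] proved analogues for surface groups. These arguments manipulate tuples of group elements, which a general category does not supply.

For the full mapping class group, the best understood quantum representations are those of SU(2) and SO(3). When the shifted level is prime, Roberts [21] proved irreducibility for SU(2), and Larsen and Wang [19] proved density for SO(3); see [8] for recent extensions. Korinman [18] decomposed the representations at certain composite levels. Andersen and Fjelstad [1] showed that algebras in a modular category can force reducibility. The converse, that in large genus all invariant vectors come from algebras, is a working assumption in [10].

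For handlebody groups, Müller and Woike [20] classified the systems of representations which are compatible with gluing. Woike [24] showed that the gluing-compatible systems of invariant vectors correspond to commutative symmetric Frobenius algebras (see also [15]). These results concern all genera at once, and do not determine the commutant in any one genus.

Our answer is that the irreducible constituents of $S(\mathcal C)$ are indexed by the *subquotients* of $\mathcal C$, together with irreducible representations of their symmetry groups. This form of answer, and its derivation from a Goursat lemma, follow Knop's treatment of tensor envelopes [17]. The Goursat lemma we use is due to Davydov, Nikshych and Ostrik [6].

Two further tools are needed. The first is an operator inequality, obtained by averaging with Perron-Frobenius weights. It replaces the pigeonhole argument on partial products used for finite groups in [9]. The second is a graded algebra of coinvariants, modelled on the ring of components of Ellenberg, Venkatesh and Westerland [12].

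The results are stated in section 2, and the basic lemmas are proved in section 3. Section 4 deduces the decomposition from a description of the invariant functionals, which is established in section 5. The closure of the image is found in section 6. Section 7 works out SU(2) at every level.

**2. The irreducible constituents.** From now on a *category* means a unitary braided fusion category, with the ribbon structure for which all $d_x>0$. We write $\mathcal C^{\rm rev}$ for $\mathcal C$ with the reverse braiding, and $\mathrm{Aut}(\mathcal C)$ for the group of isomorphism classes of braided autoequivalences.

An algebra $A$ in $\mathcal C$ is *connected étale* if it is commutative and separable and $\mathrm{Hom}(\mathbf 1,A)=\mathbb C$. Let $\mathrm{Et}(\mathcal C)$ be the set of isomorphism classes of such algebras. The local $A$-modules form a category $\mathcal C_A^0$.

*Definition 2.1.* For categories $\mathcal D$ and $\mathcal C$, let $\mathrm{Sq}(\mathcal D,\mathcal C)$ be the set of isomorphism classes of pairs $(A,F)$, where $A$ is connected étale in $\mathcal C$ and $F:\mathcal D\to\mathcal C_A^0$ is a fully faithful braided functor. Two pairs are isomorphic if some algebra isomorphism $A\to A'$ carries $F$ to a functor monoidally isomorphic to $F'$. We call $\mathcal D$ a *subquotient* of $\mathcal C$ when this set is nonempty.

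The sets $\mathrm{Sq}(\mathcal D,\mathcal C)$ and the groups $\mathrm{Aut}(\mathcal D)$ are finite, and $\mathrm{Aut}(\mathcal D)\times\mathrm{Aut}(\mathcal C)$ acts on $\mathrm{Sq}(\mathcal D,\mathcal C)$. For an irreducible representation $\pi$ of $\mathrm{Aut}(\mathcal D)$, let $m_{\mathcal C}(\mathcal D,\pi)$ be its multiplicity in the permutation representation $\mathbb C[\mathrm{Sq}(\mathcal D,\mathcal C)]$.

**Theorem 2.1.** *Fix $g$. To each category $\mathcal D$ with $2(\dim\mathcal D)^2\le g$, taken up to braided equivalence, and each irreducible representation $\pi$ of $\mathrm{Aut}(\mathcal D)$, there is attached an irreducible unitary representation $V(\mathcal D,\pi)$ of $\mathcal H_g$. These are pairwise non-isomorphic. For every category $\mathcal C$ with $2(\dim\mathcal C)^2\le g$,*

$$S(\mathcal C)\cong\bigoplus_{\mathcal D,\pi} m_{\mathcal C}(\mathcal D,\pi)\,V(\mathcal D,\pi).\tag{2.1}$$

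A category is *simple* if it has no fusion subcategories other than Vec and itself. It is *pointed* if all its simple objects are invertible.

**Theorem 2.2.** *Let $\mathcal D$ be simple, modular and not pointed, and let $g\ge2(\dim\mathcal D)^{10}$. Let $K$ be the closure of the image of $\mathcal H_g$ on $V=V(\mathcal D,\pi)$. Then:*

- *$K$ contains $\mathrm{SU}(V)$, if $V$ is not self-dual;*
- *$K$ contains the compact special orthogonal group, if $V$ is orthogonal;*
- *$K$ is the compact symplectic group, if $V$ is symplectic.*

*The first case occurs whenever $\mathcal D$ is not equivalent to $\mathcal D^{\rm rev}$.*

We make this explicit for the category $\mathcal C_k$ of SU(2) at level $k$. Its simple objects are $0,\dots,k$, and its dimension is $(k+2)/(2\sin^2(\pi/(k+2)))$. Let $\mathcal Z_k$ be the subcategory generated by the object $k$, and $\mathcal C_k^e$ the one generated by the even objects. When $4\mid k$, let $\mathcal L_k$ be the category of local modules over $0\oplus k$. Write $V(\mathcal D)$ when $\pi$ is trivial, so that $V(\mathrm{Vec})=\mathbb C$, and put

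$$W_k=\mathbb C\oplus V(\mathcal Z_k)\oplus V(\mathcal C_k^e)\oplus V(\mathcal C_k).$$

**Corollary 2.3.** *For $k\ge3$ and $g\ge2(\dim\mathcal C_k)^2$, the decomposition of $S(\mathcal C_k)$ into irreducibles is:*

- $W_k$, *for $k$ odd;*
- $W_k\oplus V(\mathcal C_k,\mathrm{sgn})$, *for $k\equiv2\pmod 4$;*
- $W_k\oplus\mathbb C\oplus V(\mathcal L_k)$, *for $k\equiv0\pmod 4$;*

*except that at four levels the following summands must be added:*

- $V\big((G_2)_1^{\rm rev}\big)$, *for $k=8$;*
- $\mathbb C\oplus V(\mathcal Z_{10})\oplus V\big(\mathrm{Spin}(5)_1\big)$, *for $k=10$;*
- $2\,V(\mathcal L_{16},\pi_2)$, *for $k=16$, where $\pi_2$ is the two-dimensional irreducible representation of $\mathrm{Aut}(\mathcal L_{16})=S_3$;*
- $\mathbb C\oplus V\big((G_2)_1\big)$, *for $k=28$.*

*For odd $k\ge 3$ and $g\ge2(\dim\mathcal C_k^e)^{10}$, the closure of $\mathcal H_g$ on the SO(3) space $S(\mathcal C^e_k)$ contains the special unitary group of the orthogonal complement of the empty skein.*

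*Remarks 2.1.* For $k=1,2$ some of the four categories in $W_k$ coincide, and $S(\mathcal C_k)$ is $W_k$ with the repetitions removed. Some lower bound on $g$ is unavoidable in Theorem 2.1. For $\mathcal C=\mathrm{Rep}(\mathbb Z_2^m)$ and $g<m$, the space of invariants is smaller than (2.1) predicts, because no $g$-tuple generates the group.

**3. Skeins, étale algebras and Perron-Frobenius.** This section collects the known facts we use and proves three lemmas, valid for any category $\mathcal C$.

A *filling system* in a handlebody is a finite set of disjoint properly embedded discs which cut it into balls. By semisimplicity, the skein module is a direct sum, over the labellings of these discs by simple objects, of the tensor products of the morphism spaces of the balls [22,23]. In particular,

$$S(\mathcal C)=\bigoplus_{x_1,\dots,x_g}\mathrm{Hom}(\mathbf 1,x_1\otimes x_1^*\otimes\cdots\otimes x_g\otimes x_g^*).\tag{3.1}$$

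It follows that $S(\mathcal C\boxtimes\mathcal C')=S(\mathcal C)\otimes S(\mathcal C')$. It also follows that $S(\mathcal C)$ is a subrepresentation of the skein module of the Drinfeld centre of $\mathcal C$. The centre is unitary and modular, so $S(\mathcal C)$ is a unitary representation of $\mathcal H_g$ [22]. The group $\mathrm{Aut}(\mathcal C)$ acts on $S(\mathcal C)$ by relabelling, and commutes with $\mathcal H_g$.

We need four facts about étale algebras.

**(E1)** Let $A$ be connected étale. Then its twist is $\theta_A=1$, and the pairing $A\otimes A\to A\to\mathbf 1$ is nondegenerate. The $A$-modules form a fusion category $\mathcal C_A$ of dimension $D/\dim A$. The subcategory $\mathcal C^0_A$ is unitary and ribbon, with the twist inherited from $\mathcal C$ [3,4,5,16].

**(E2)** Conversely, let $A$ be a commutative algebra with $\mathrm{Hom}(\mathbf 1,A)=\mathbb C$ and $\theta_A=1$, for which this pairing is nondegenerate. Since $\dim A>0$, it is étale [5,16].

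**(E3)** The étale algebras of $\mathcal C_B^0$ are the étale algebras of $\mathcal C$ which contain $B$ [5, Proposition 3.16]. The connected étale algebras of $\mathrm{Rep}(G)$ are the function algebras $\mathrm{Fun}(G/K)$, and their free module functors are restriction to $K$ [16].

**(E4)** The object $\bigoplus_x x^*\boxtimes x$ is a connected étale algebra in $\mathcal C\boxtimes\mathcal C^{\rm rev}$, called *canonical*. By [6, Theorem 3.6], every connected étale algebra $A$ in $\mathcal C_1\boxtimes\mathcal C_2$ is built from canonical ones. Namely, $A$ determines, and is determined by:

- the connected étale algebras $A_i=A\cap\mathcal C_i$;
- fusion subcategories $\mathcal D_i\subset(\mathcal C_i)^0_{A_i}$;
- a braided equivalence $\mathcal D_1^{\rm rev}\to\mathcal D_2$, up to isomorphism.

The algebra $A$ is the canonical algebra of $\mathcal D_1\boxtimes\mathcal D_2$, regarded as an algebra containing $A_1\boxtimes A_2$.

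An isomorphism between two algebras in (E4) restricts to isomorphisms of their $A_i$. Hence there is a bijection

$$\mathrm{Et}(\mathcal C^{\rm rev}\boxtimes\mathcal C')\cong\coprod_{\mathcal D}\big(\mathrm{Sq}(\mathcal D,\mathcal C)\times\mathrm{Sq}(\mathcal D,\mathcal C')\big)\big/\mathrm{Aut}(\mathcal D),\tag{3.2}$$

compatible with $\mathrm{Aut}(\mathcal C)\times\mathrm{Aut}(\mathcal C')$.

Among any $|G|$ elements of a finite group $G$, some consecutive ones have product 1. The first lemma is the corresponding statement for $\mathcal C$. Let $\Pi(X)\in\mathrm{End}(X)$ be the projection onto the $\mathbf 1$-isotypic part of $X$. For $X=X_1\otimes\cdots\otimes X_n$ and $0\le i<j\le n$, put

$$\Pi_{ij}=1\otimes\Pi(X_{i+1}\otimes\cdots\otimes X_j)\otimes1\ \in\ \mathrm{End}(X).$$

**Lemma 3.1.** *If $n+1>D$, then $\sum_{i<j}\Pi_{ij}$ is invertible.*

*Proof.* Embed $\mathrm{End}(X)$ diagonally in the C\*-algebra $\bigoplus_b\mathrm{End}(X\otimes b)$, where $b$ runs over the simple objects. With $\mathrm{tr}_b$ denoting the partial trace, define

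$$E(T)=D^{-1}\sum_b d_b\,\mathrm{tr}_b(T_b).$$

This map is positive and unital, and it is a map of $\mathrm{End}(X)$-bimodules.

For $0\le j\le n$, let $P_j$ be the projection with components $1\otimes\Pi(X_{j+1}\otimes\cdots\otimes X_n\otimes b)$. For simple $z$ we have $\mathrm{tr}_b\,\Pi(z\otimes b)=\delta_{b,z^*}/d_z$. Therefore $E(P_j)=1/D$.

For $i<j$ we have $P_iP_j=P_jP_i=\Pi_{ij}P_j$, and so $E(P_iP_j)=\Pi_{ij}/D$. Put $N=\sum_jP_j$. Since $E(N)$ is a scalar, positivity gives $E(N^2)\ge E(N)^2$. This reads

$$2\sum_{i<j}\Pi_{ij}\ \ge\ (n+1)\Big(\frac{n+1}{D}-1\Big)>0.\qquad\blacksquare$$

Next we assemble the coinvariants of all genera into one algebra. Take a cube with $g$ one-handles attached to its front face. Call the union of the other five faces the *marked disc*, and the rest of the boundary the *free surface*. Let $\mathcal T_g(X,Y)$ be the skein module of this manifold, with $X$ entering at the bottom and $Y$ leaving at the top, modulo all diffeomorphisms which fix the marked disc pointwise. Stacking and juxtaposition make $\mathcal T=\bigoplus_g\mathcal T_g$ a graded monoidal category, with $\mathcal T_0=\mathcal C$.

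Define $R_g\in\mathcal C$ by $\mathrm{Hom}(X,R_g)=\mathcal T_g(X,\mathbf 1)$. Every element of $\mathcal H_g$ has a representative fixing the marked disc, so

$$\mathrm{Hom}(\mathbf 1,R_g)=\text{the coinvariants of }\mathcal H_g\text{ in }S(\mathcal C).\tag{3.3}$$

Juxtaposition makes $R=\bigoplus_gR_g$ a graded algebra. Each handle can be put on its own knob, joined to the cube along a disc, so $R$ is generated by $R_1$. The diffeomorphisms which exchange two knobs, or turn one knob, show that $R$ is commutative and that $\theta_R=1$. Collecting all the handles on a single knob gives

$$\mathcal T(X,Y)=\mathrm{Hom}(X,Y\otimes R).$$

This identifies $\mathcal T$ with the monoidal category of free $R$-modules.

For $f:X\to Y\otimes R$, let $c(f)\subset R$ be the image of the adjoint map $Y^*\otimes X\to R$. We call it the object of *coefficients* of $f$. It satisfies $c(f\otimes f')=c(f)c(f')$.

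Let $u\in\mathcal T_1(\mathbf 1,\mathbf 1)$ be the empty skein. In the cube with one handle, draw an arc on the free surface which runs from bottom to top and passes once over the handle. Let $p_X\in\mathcal T_1(X,X)$ be an $X$-labelled ribbon lying just beneath this arc, parallel to the surface. The objects $c(p_X)$ span $R_1$.

**Lemma 3.2.** *For all objects $X,Y$ and all $f\in\mathcal T(X,Y)$,*

$$p_{\mathbf 1}=u,\tag{3.4a}$$

$$p_X\circ\theta_X=p_X,\tag{3.4b}$$

$$p_Y\circ f=f\circ p_X,\tag{3.4c}$$

$$p_X\otimes p_Y=p_{X\otimes Y}\circ(p_X\otimes1_Y).\tag{3.4d}$$

*Proof.* Equation (3.4a) is the definition. Twisting along the cocore disc of the handle gives (3.4b).

For (3.4c), start from the cube with one handle. Replace a small half-ball centred on the arc by the cube with handles which represents $f$. This gives $p_Y\circ f$ when the half-ball is near the start of the arc, and $f\circ p_X$ when it is near the end. Sliding the half-ball along the arc is a diffeomorphism between the two.

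Each side of (3.4d) is a genus 2 handlebody with ribbons beneath two disjoint arcs, $\alpha$ labelled $X$ and $\beta$ labelled $Y$. On each side there are disjoint meridian discs $D_\alpha,D_\beta$, each meeting its own arc once and missing the other. On the left these are the two cocores. On the right, $D_\alpha$ is the cocore of the lower handle. The disc $D_\beta$ is the band sum, along $\alpha$, of the upper cocore with a parallel copy of $D_\alpha$.

Cut along these discs. In both cases we obtain a ball with four discs in its boundary, joined to the same four points of the edge of the marked disc by disjoint arcs. Any two such configurations are diffeomorphic relative to the marked disc. Regluing gives a diffeomorphism which matches the arcs, and hence the ribbons. ∎

For a connected étale algebra $A$ and an $A$-module $M$, let $p^A_M$ be the projection onto the sum of those submodules of $M$ which are isomorphic to $A$. The map in the next lemma is dual to the invariant vectors of [15,24]. We give a direct construction.

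**Lemma 3.3.** *For each connected étale algebra $A$ there is an algebra homomorphism $Z_A:R\to A$ which sends $u$ to $1$ and $p_X$ to $p^A_{X\otimes A}$.*

*Proof.* Consider a ribbon graph in a ball, with outgoing legs $X_i$, and morphisms $\alpha_i:X_i\to A$. Apply the $\alpha_i$ and multiply in $A$. This gives a number, or an element of $\mathrm{Hom}(Y,A)$ if there is also a marked incoming leg $Y$. The result does not depend on how the legs are ordered or straightened, because $A$ is commutative and $\theta_A=1$.

In particular a single ribbon pairs $\mathrm{Hom}(X,A)$ with $\mathrm{Hom}(X^*,A)$. By (E1) this pairing is perfect. Choose dual bases $\alpha_j,\alpha^j$.

Now take a filling system which misses the marked disc. Cut a skein along it, insert $\sum_j\alpha_j\otimes\alpha^j$ at each disc, and multiply the values of the balls. Adding a disc to the system does not change the result. Indeed, the new disc splits a ball in two. A piece which does not contain the marked disc evaluates to some $\gamma:X\to A$, and $\sum_j\langle\gamma,\alpha^j\rangle\alpha_j=\gamma$.

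Any two filling systems $\Delta,\Delta'$ are related, through filling systems, by isotopies and by additions and removals of discs. To see this, first remove their circles of intersection by an isotopy. If an arc of intersection remains, take one which is outermost in $\Delta'$, and surger the corresponding disc $\delta\in\Delta$ into two discs. Add both of these to $\Delta$. Together with $\delta$ they bound a small ball, so $\delta$ can now be removed. This lowers the number of intersections. When none remain, $\Delta\cup\Delta'$ is a filling system containing both.

So the evaluation is independent of the system, and is therefore invariant under diffeomorphisms. It defines $Z_A:R\to A$, which is multiplicative and sends $u$ to 1.

Finally, $\alpha_j$ and $\alpha^j$ induce module maps $a_j:X\otimes A\to A$ and $b_j:A\to X\otimes A$, with $a_ib_j=\delta_{ij}$. The $a_j$ form a basis of the module maps to $A$. Hence $Z_A(p_X)=\sum_jb_ja_j=p^A_{X\otimes A}$. ∎

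By (3.3), $Z_A$ gives an $\mathcal H_g$-invariant functional on $S(\mathcal C)$, which we denote by the same symbol. The construction shows that $Z_{A\boxtimes A'}=Z_A\otimes Z_{A'}$. It also shows that $\mathrm{Aut}(\mathcal C)$ permutes the $Z_A$ as it permutes $\mathrm{Et}(\mathcal C)$.

**4. The proof of Theorem 2.1.** In the next section we will use Lemmas 3.1–3.3 to prove:

**Proposition 5.1′.** *If $g\ge2\dim\mathcal C$, the functionals $Z_A$, for $A\in\mathrm{Et}(\mathcal C)$, form a basis of the $\mathcal H_g$-invariant functionals on $S(\mathcal C)$.*

In particular $\mathrm{Et}(\mathcal C)$ is finite. By (3.2), so are the sets $\mathrm{Sq}(\mathcal D,\mathcal C)$ and the groups $\mathrm{Aut}(\mathcal C)$.

To pass from functionals to intertwiners we need the dual of $S(\mathcal C)$. The canonical algebra gives an invariant pairing $\langle\ ,\ \rangle$ of $S(\mathcal C)$ with $S(\mathcal C^{\rm rev})$. In the decomposition (3.1), it pairs the summand labelled $(x_i)$ only with the summand labelled $(x_i^*)$. On these summands it is, up to a nonzero scalar and a braiding, the evaluation pairing of some $\mathrm{Hom}(\mathbf 1,U)$ with $\mathrm{Hom}(\mathbf 1,U^*)$. It is therefore perfect. Autoequivalences acting on both factors preserve the canonical algebra, so

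$$S(\mathcal C^{\rm rev})\cong S(\mathcal C)^*\tag{4.1}$$

as representations of $\mathcal H_g\times\mathrm{Aut}(\mathcal C)$.

For the rest of this section all categories satisfy $2(\dim)^2\le g$, and we take one from each equivalence class. Apply Proposition 5.1′ to $\mathcal C^{\rm rev}\boxtimes\mathcal C'$. Using (4.1), and the self-duality of permutation representations, we get

$$\mathrm{Hom}_{\mathcal H_g}\big(S(\mathcal C),S(\mathcal C')\big)\cong\mathbb C\big[\mathrm{Et}(\mathcal C^{\rm rev}\boxtimes\mathcal C')\big]\tag{4.2}$$

as representations of $\mathrm{Aut}(\mathcal C)\times\mathrm{Aut}(\mathcal C')$.

By (E1), every subquotient of $\mathcal C$ other than $\mathcal C$ itself has dimension at most $\dim\mathcal C-1$. Also $\mathrm{Sq}(\mathcal C,\mathcal C)=\mathrm{Aut}(\mathcal C)$. We may therefore define virtual unitary representations $P(\mathcal C)$ of $\mathcal H_g\times\mathrm{Aut}(\mathcal C)$ recursively, by

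$$S(\mathcal C)=\sum_{\mathcal D}\big(\mathbb C[\mathrm{Sq}(\mathcal D,\mathcal C)]\otimes P(\mathcal D)\big)^{\mathrm{Aut}(\mathcal D)}.\tag{4.3}$$

The term $\mathcal D=\mathcal C$ here is $P(\mathcal C)$. Extend $\mathrm{Hom}_{\mathcal H_g}$ bilinearly to virtual representations.

**Proposition 4.1.** *The virtual representation $\mathrm{Hom}_{\mathcal H_g}(P(\mathcal C),P(\mathcal C'))$ of $\mathrm{Aut}(\mathcal C)\times\mathrm{Aut}(\mathcal C')$ is zero if $\mathcal C\ne\mathcal C'$. If $\mathcal C=\mathcal C'$, it is the two-sided regular representation $\mathbb C[\mathrm{Aut}(\mathcal C)]$.*

*Proof.* By (4.3), the left side of (4.2) equals

$$\sum_{\mathcal D,\mathcal D'}\Big(\mathbb C[\mathrm{Sq}(\mathcal D,\mathcal C)]\otimes\mathbb C[\mathrm{Sq}(\mathcal D',\mathcal C')]\otimes\mathrm{Hom}_{\mathcal H_g}\big(P(\mathcal D),P(\mathcal D')\big)\Big)^{\mathrm{Aut}(\mathcal D)\times\mathrm{Aut}(\mathcal D')}.$$

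Replace each Hom in this sum by its asserted value. The sum becomes the permutation representation on the right side of (3.2). By (4.2), the total has not changed.

By induction on $\lfloor\dim\mathcal C\rfloor+\lfloor\dim\mathcal C'\rfloor$, no term with $(\mathcal D,\mathcal D')\ne(\mathcal C,\mathcal C')$ has changed. So the remaining term has not changed either, which is the assertion. ∎

Now define virtual representations $V(\mathcal D,\pi)$ of $\mathcal H_g$ by

$$P(\mathcal D)=\sum_\pi V(\mathcal D,\pi)\otimes\pi^*.$$

Then (4.3) becomes (2.1). Proposition 4.1 says that the $V(\mathcal D,\pi)$ are orthonormal for the form $\dim\mathrm{Hom}_{\mathcal H_g}$. Hence they are, up to sign, distinct irreducible representations.

The coefficient of $V(\mathcal D,\pi)$ in the true representation $S(\mathcal D)$ is $\dim\pi>0$. So every sign is positive, and Theorem 2.1 follows.

*Remark 4.1.* We may now regard $P(\mathcal C)$ as a subrepresentation of $S(\mathcal C)$. It is the sum of those constituents which occur in no $S(\mathcal D)$ with $\dim\mathcal D<\dim\mathcal C$. By (4.1), it follows that $P(\mathcal C)^*\cong P(\mathcal C^{\rm rev})$.

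**5. Stabilization calculations.** Here we prove Proposition 5.1′. We first show that the coinvariants stabilize, and then identify their limit.

Let $Q$ be the quotient of the tensor algebra of $R_1$ by the ideal generated by $\ker(R_1\otimes R_1\to R_2)$. It maps onto $R$, and agrees with $R$ in degrees at most 2. Braidings and twists of tensor powers of $R_1$ are composed of those of $R_1$ itself. So $Q$ is commutative and $\theta_Q=1$.

The relations (3.4) hold for free $Q$-modules. This is immediate for those of degree at most 2, which leaves (3.4c) for $f$ of degree $h>1$. Such an $f$ lifts to a morphism $X\to Y\otimes R_1^{\otimes h}$ of $\mathcal C$. It is therefore a composite of morphisms of degrees 0 and 1, for each of which (3.4c) holds.

Put $n=\lfloor D\rfloor$.

**Proposition 5.1.** *Multiplication by $u$ is an isomorphism $Q_g\to Q_{g+1}$ for all $g\ge2n$.*

*Proof.* The object $Q_n$ is spanned by the coefficients of the morphisms $F=p_{X_1}\otimes\cdots\otimes p_{X_n}$. Fix $i<j$ and put $Y=X_{i+1}\otimes\cdots\otimes X_j$. Iterating (3.4d), and then applying (3.4c), gives

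$$p_{X_{i+1}}\otimes\cdots\otimes p_{X_j}=(p_{X_{i+1}}\otimes\cdots\otimes p_{X_{j-1}}\otimes1)\circ p_Y.$$

By (3.4a) and (3.4c), $p_Y\circ\Pi(Y)=u\,\Pi(Y)$. So each $F\circ\Pi_{ij}$ has coefficients in $uQ_{n-1}$. By Lemma 3.1, so does $F$. Thus $Q_n=uQ_{n-1}$, and $u:Q_g\to Q_{g+1}$ is onto for all $g\ge n-1$.

For injectivity, choose a section $s:Q_n\to Q_{n-1}$ of $u$, and let $m=g+1\ge2n+1$. Define two maps $\sigma_1,\sigma_2:R_1^{\otimes m}\to Q_{m-1}$. The first applies $s$ to the product of the first $n$ factors and then multiplies. The second does the same with the last $n$ factors.

Since $u$ is central, both maps equal $u$ times the map which applies $s$ to both blocks. So $\sigma_1=\sigma_2$.

Now $\sigma_1$ kills the quadratic relations in positions $(i,i+1)$ whenever $i\ne n$. Similarly $\sigma_2$ kills them whenever $i\ne m-n$. As $n\ne m-n$, the common map descends to $\sigma:Q_m\to Q_{m-1}$. Putting $u$ in the last position and using $\sigma_1$, we find $\sigma\circ u=1$. ∎

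Let $Q_\infty=Q/(u-1)$. This is the direct limit of the $Q_g$, so it is isomorphic to $Q_g$ for every $g\ge2n$. It is a commutative algebra in $\mathcal C$ with trivial twist, and it is generated by the $c(p_X)$. Each $Z_A$ induces a homomorphism $Q_\infty\to A$.

Over $Q_\infty$, the morphisms $p_X$ commute with all morphisms of free modules. Taking $Y=\mathbf 1$ in (3.4d) shows that they are idempotent.

**Proposition 5.2.** (a) *$Q_\infty$ is a product of connected étale algebras.*

(b) *Each $Z_A$ is nonzero on exactly one factor, and this gives a bijection from $\mathrm{Et}(\mathcal C)$ to the set of factors.*

*Proof.* (a) Split $Q_\infty$ using the primitive idempotents of the finite-dimensional commutative algebra $\mathrm{Hom}(\mathbf 1,Q_\infty)$. Let $T$ be one factor. Then $\mathrm{Hom}(\mathbf 1,T)$ is local, with nilpotent maximal ideal $\mathfrak m$.

Every proper ideal $I$ of $T$ has $\mathrm{Hom}(\mathbf 1,I)\subset\mathfrak m$. So the sum $J$ of all proper ideals is proper, and it contains the nilpotent ideal $\mathfrak mT$. The quotient $B=T/J$ is simple, with $\mathrm{Hom}(\mathbf 1,B)=\mathbb C$. The radical of the pairing $B\otimes B\to\mathbf 1$ is a proper ideal, hence zero. By (E2), $B$ is connected étale.

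By Lemma 3.1, $J^{\otimes n}$ is the sum of the images of the $\Pi_{ij}$. Multiplication carries each of these images into $\mathfrak mT$. Thus $J^n\subset\mathfrak mT$, and $J$ is nilpotent.

It follows that $T\to B$ has a section which is an algebra homomorphism. This is the Wedderburn-Malcev argument (see [2] for monoidal categories). One lifts through the quotients $T/J^r$ in turn. Each obstruction is a Hochschild 2-cocycle $B\otimes B\to J^r/J^{r+1}$, and it is a coboundary because $B$ is separable.

Let $p'_X$ be obtained from $p_X$ by applying $T\to B\to T$ to its coefficients. Then $p_X$ and $p'_X$ are idempotent endomorphisms of $X\otimes T$, and they commute by (3.4c). Their difference $e$ therefore satisfies $e^3=e$. But $e$ has coefficients in $J$, so it is nilpotent. Hence $e=0$.

So the generators of $T$ lie in the image of the section, and $T=B$.

(b) Fix a factor $B$. Every $B$-module is a summand of a free one. By (3.4c), $p$ therefore extends to an idempotent natural endomorphism $p_M$ of all $B$-modules $M$, and (3.4d) continues to hold. On a simple module, $p_M$ is 0 or 1.

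Let $\mathcal E$ consist of the modules with $p_M=1$. By (3.4a) and (3.4d), it is a fusion subcategory of $\mathcal C_B$.

Write $\underline M$ for the object of $\mathcal C$ underlying $M$, and $a:\underline M\otimes B\to M$ for the action. Naturality with respect to $a$ gives $p_M=a\circ p_{\underline M}$. Then (3.4b) gives $p_M\theta_M=p_M$. So every $M\in\mathcal E$ has $\theta_M=1$. Since $\theta_B=1$ too, such an $M$ is local.

Thus $\mathcal E$ is a subcategory of $\mathcal C_B^0$ with trivial twist and positive dimensions. It is therefore symmetric, and by Deligne's theorem [7] it is $\mathrm{Rep}(G)$ for a finite group $G$. Let $A_B\supset B$ be the connected étale algebra corresponding to $\mathrm{Fun}(G)$ under (E3).

If $M\in\mathcal E$, then $M\otimes_BA_B$ is a sum of copies of $A_B$. If $M$ is simple and not in $\mathcal E$, then

$$\mathrm{Hom}_{A_B}(M\otimes_BA_B,A_B)=\mathrm{Hom}_B(M,A_B)=0.$$

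So the composite $Q_\infty\to B\to A_B$ carries $p$ to $p^{A_B}$. It agrees with $Z_{A_B}$ on generators, and hence equals it. Every factor $B$ therefore arises from some algebra.

Conversely, let $A$ be any connected étale algebra. Since $A$ is connected, $Z_A$ is nonzero on exactly one factor $B$. Since $B$ is simple, $Z_A$ embeds it in $A$. By Lemma 3.3,

$$p^A_{M\otimes_BA}=p_M\otimes1\tag{5.1}$$

for free $B$-modules $M$, and hence for all $B$-modules.

If $M\subset A$ is a simple $B$-submodule, the left side of (5.1) is nonzero, so $M\in\mathcal E$. Thus $A\in\mathcal E$, and by (E3) $A=\mathrm{Fun}(G/K)$ for some subgroup $K$. Equation (5.1) now says that $K$ acts trivially on every representation of $G$. So $K=1$ and $A\cong A_B$. ∎

For $g\ge2n$, the two propositions show that the $Z_A$ give an isomorphism

$$\mathrm{Hom}(\mathbf 1,Q_g)\longrightarrow\mathbb C^{\mathrm{Et}(\mathcal C)}.$$

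By Lemma 3.3 this map factors through the quotient $\mathrm{Hom}(\mathbf 1,R_g)$, so it is an isomorphism on that quotient as well. In view of (3.3), this proves Proposition 5.1′.

**6. Moment calculations.** We now prove Theorem 2.2, by finding the invariants in tensor products of the $V(\mathcal D,\pi)$.

**Proposition 6.1.** *Let $\mathcal C_1,\dots,\mathcal C_m$ be simple, modular and not pointed, of dimensions $D_1,\dots,D_m$. Suppose $g\ge2\prod_iD_i$, and $g\ge2D_i^2$ for each $i$. Put $V_i=V(\mathcal C_i,\pi_i)$. Then the natural map*

$$\bigoplus_{\mu}\ \bigotimes_{\{i,j\}\in\mu}\mathrm{Hom}_{\mathcal H_g}(V_i\otimes V_j,\mathbb C)\longrightarrow\mathrm{Hom}_{\mathcal H_g}(V_1\otimes\cdots\otimes V_m,\mathbb C)\tag{6.1}$$

*is an isomorphism, where $\mu$ runs over the perfect matchings of $\{1,\dots,m\}$.*

*Proof.* The map (6.1) respects direct sums in each variable. So it suffices to prove the statement with $P_i=P(\mathcal C_i)$ in place of $V_i$.

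Let $A$ be connected étale in $\mathcal C_1\boxtimes\cdots\boxtimes\mathcal C_m$. Applying (E4) to $\mathcal C_i$ and the product of the other factors gives an algebra $A_i$ and a subcategory $\mathcal D_i\subset(\mathcal C_i)^0_{A_i}$. Call $A$ *full* if $A_i=\mathbf 1$ and $\mathcal D_i=\mathcal C_i$ for every $i$.

*Step 1: if $A$ is not full, then $Z_A$ vanishes on $P_1\otimes\cdots\otimes P_m$.*

Choose $i$ with $\dim\mathcal D_i<D_i$. Define $\kappa:S(\mathcal C_i)\to S(\mathcal D_i)$ in the coordinates (3.1), as follows. At each handle, with label $x$, sum over the simple $M\in\mathcal D_i$ and over dual bases of $\mathrm{Hom}(x,M)$ and $\mathrm{Hom}(x^*,M^*)$. Apply these morphisms to the two legs, and pass to the tensor product over $A_i$. Define $\kappa'$ in the same way for the product of the other factors.

As an object, $A=\bigoplus_MM\boxtimes M'$, where $M'$ corresponds to $M^*$ under the equivalence in (E4). So the dual bases used in Lemma 3.3 are products of those just used and those of the canonical algebra. This gives

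$$Z_A(f\otimes f')=\langle\kappa f,\kappa'f'\rangle.\tag{6.2}$$

Apply the same formula to the algebra in $\mathcal C_i\boxtimes\mathcal D_i^{\rm rev}$ determined by $A_i$, the trivial algebra, and the identity functor of $\mathcal D_i$. There $\kappa'$ is the identity. Since the pairing is perfect and invariant, $\kappa$ commutes with $\mathcal H_g$. By Remark 4.1, $\kappa$ kills $P_i$, and Step 1 follows from (6.2).

*Step 2: the full algebras are the products, over a perfect matching, of canonical algebras of equivalences $\mathcal C_i^{\rm rev}\to\mathcal C_j$.*

First note that any fusion subcategory of the product is a product of some of the $\mathcal C_i$. Indeed, suppose it contains a simple object $x$ with $i$th component $x_i\ne\mathbf 1$. Since $\mathcal C_i$ is simple and not pointed, $x_i$ is not invertible. So $x\otimes x^*$ contains a nontrivial simple object of $\mathcal C_i$, and this generates $\mathcal C_i$.

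We show by induction on $m$ that any $A$ with all $A_i=\mathbf 1$ is a product of canonical algebras over a partial matching. The algebra $A'=A\cap(\mathcal C_1\boxtimes\cdots\boxtimes\mathcal C_{m-1})$ is of this form. The canonical algebra of a modular category has only trivial local modules [5]. So the local $A'$-modules form the product of the unmatched factors.

By (E4), $A$ is obtained from $A'$ by pairing a subcategory of this product with a subcategory of $\mathcal C_m$. If both subcategories are trivial, then $A=A'$. Otherwise the second is $\mathcal C_m$, so the first is simple and is a single unmatched $\mathcal C_i$. This completes the induction. Such a product is full exactly when the matching is perfect.

*Step 3: the conclusion.*

An invariant functional on $\bigotimes_iP_i$ extends by zero to $\bigotimes_iS(\mathcal C_i)$. So Proposition 5.1′ and Steps 1 and 2 show that (6.1) is onto.

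For two factors, the number of full algebras equals $\dim\mathrm{Hom}_{\mathcal H_g}(P_i\otimes P_j,\mathbb C)$, by Proposition 4.1 and Remark 4.1. So the full $Z_A$ restrict to a basis of that space. Extended by zero, the basis element belonging to $A$ is $Z_A$ plus a combination of functionals of algebras which are not full.

Taking tensor products, the same description holds for the image of each basis element of the left side of (6.1). Different basis elements give different full algebras. By Proposition 5.1′, their images are linearly independent. ∎

We combine this with the theorem of Guralnick and Tiep on Larsen's conjecture [14, Theorem 1.4]. Let $\dim V\ge5$, and let $\mathbf G$ be $\mathrm{GL}(V)$, $\mathrm O(V)$ or $\mathrm{Sp}(V)$. Suppose a closed subgroup $G\subset\mathbf G$, with reductive identity component, has the same invariants as $\mathbf G$ in $(V\otimes V^*)^{\otimes4}$. Then $G\supset[\mathbf G,\mathbf G]$, unless $\dim V=6$, $\mathbf G=\mathrm{Sp}(V)$ and $G=2J_2$.

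*Proof of Theorem 2.2.* By Remark 4.1, $V^*=V(\mathcal D^{\rm rev},\pi')$ for some $\pi'$. Together with Theorem 2.1, this gives the last assertion. It also allows us to apply Proposition 6.1 to any tensor product of at most ten copies of $V$ and $V^*$.

Let $G$ be the Zariski closure of $K$, which is reductive. Take $\mathbf G=\mathrm{GL}(V)$ if $V$ is not self-dual, and otherwise take the stabilizer of the invariant bilinear form. By Proposition 6.1, the invariants of $G$ in $(V\otimes V^*)^{\otimes4}$ are spanned by products of invariant pairings. They are therefore invariants of $\mathbf G$.

Proposition 6.1 also shows that the 120 permutations of $V^{\otimes5}$ are linearly independent, so $\dim V\ge5$. In the self-dual case, it shows that the 105 matchings of eight vectors are independent. This excludes a six-dimensional symplectic space, in which the Pfaffian of any eight vectors vanishes.

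Hence $G\supset[\mathbf G,\mathbf G]$. Since $K=G\cap\mathrm U(V)$, the theorem follows. ∎

**7. The levels of SU(2).** To prove Corollary 2.3 we list the subquotients of $\mathcal C_k$ and their symmetries.

By [16], the nontrivial connected étale algebras of $\mathcal C_k$ are, up to isomorphism:

- the algebra $0\oplus k$, for $4\mid k$;
- one algebra for $k=10$, with local modules $\mathrm{Spin}(5)_1$;
- one algebra for $k=28$, with local modules $(G_2)_1$.

By [11], $\mathrm{Aut}(\mathcal C_k)$ is $\mathbb Z_2$ for $k=6,10,14,\dots$, and is trivial otherwise. The group $\mathrm{Aut}(\mathcal L_k)$ is $\mathbb Z_2$, except that $\mathrm{Aut}(\mathcal L_{16})=S_3$.

*7.1.* Consider first $A=\mathbf 1$. The fusion subcategories are $\mathrm{Vec}$, $\mathcal Z_k$, $\mathcal C_k^e$ and $\mathcal C_k$. The first two have trivial symmetry group.

A braided autoequivalence of $\mathcal C_k^e$ sends the object $2$ to $2$ or $k-2$, by dimensions. If $k-2\neq 2$, the fusion rules allow the second possibility only for $k=6$, and there the twists differ. So the object $2$ is fixed. The category is generated by the trivalent vertex on this object, and rescaling the vertex shows that the autoequivalence is trivial.

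So $A=\mathbf 1$ contributes $W_k$. It also contributes $V(\mathcal C_k,\mathrm{sgn})$ when $\mathrm{Aut}(\mathcal C_k)=\mathbb Z_2$.

*7.2.* Next take $A=0\oplus k$. Its nontrivial automorphism exchanges the two summands of the module induced from the object $k/2$. So the pairs $(A,F)$ with $F$ an equivalence form the set $\mathrm{Aut}(\mathcal L_k)/\mathbb Z_2$. This is a single point unless $k=16$. For $k=16$ its permutation representation is $1\oplus\pi_2$.

The fusion rules show that $\mathcal L_k$ is simple for $k\ne8$. The category $\mathcal L_8$ is the product of two copies of $(G_2)_1^{\rm rev}$, which are exchanged by the automorphism of $A$. Thus $A$ contributes $\mathbb C\oplus V(\mathcal L_k)$, together with the extra terms listed for $k=8$ and $k=16$.

*7.3.* The subcategories of $\mathrm{Spin}(5)_1$ are $\mathrm{Vec}$, $\mathrm{sVec}\cong\mathcal Z_{10}$ and itself. Those of $(G_2)_1$ are $\mathrm{Vec}$ and itself. All have trivial symmetry group. This gives the extra terms for $k=10$ and $k=28$.

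*7.4.* For odd $k\ge3$, the category $\mathcal C_k^e$ is simple, modular and not pointed, and $S(\mathcal C_k^e)=\mathbb C\oplus V(\mathcal C_k^e)$. The object $2$ is determined by its dimension, and its twist $e^{4\pi i/(k+2)}$ is not real. So $\mathcal C_k^e$ is not equivalent to its reverse. Theorem 2.2 now gives the last statement of the corollary.

**8. Conclusion.** In large genus, the decomposition of a skein module under the handlebody group is independent of the genus, and can be read from the subquotients of the category. The constituents attached to simple non-pointed modular categories have images dense in classical groups, up to scalars and finite index. They play the part that the alternating actions play in Gilman's theorem.

Several questions remain. Our bounds on the genus are polynomial in $D$, while the example in Remarks 2.1 forces only a logarithmic bound. For the categories $\mathcal C_k$ one may hope for a bound independent of $k$, but Lemma 3.1 does not give one. We have also not found the closure of the image on $V(\mathcal D,\pi)$ when $\mathcal D$ is not simple.

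Unitarity is used in Lemma 3.1, in complete reducibility, and in the identification of $\mathcal E$ with $\mathrm{Rep}(G)$. The arguments do not cover non-unitary categories. Finally, Theorem 2.2 depends through [14] on the classification of finite simple groups, whereas Theorem 2.1 does not.
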